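\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\Gamma}
\newcommand{\J}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\sC}{\mathsf C}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The wheeled PROP of a finite cover]{On the stable cohomology of finite index subgroups of $\Aut(F_n)$ with Prym coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a normal subgroup of finite index in $F_n$, and let $\G$ be any finite index subgroup of $\Aut(F_n)$ acting trivially on $F_n/R$. We compute the cohomology of $\G$ with coefficients in the mixed tensor powers of $H_1(R;\C)$, in a stable range which depends neither on $R$ nor on $\G$. In this range the resulting wheeled PROP is generated by Kawazumi's class $h_1$, the deck transformations and the base point classes. In particular, Borel's stability theorem with twisted coefficients has an analogue for $\Aut(F_n)$.
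\end{abstract}
\maketitle

\section{Introduction}

We study the cohomology of finite index subgroups $\G\subset\Aut(F_n)$ with coefficients in
$$B_{l,q}(R):=\Hom(H_R^{\otimes l},H_R^{\otimes q}),\qquad H_R:=H_1(R;\C).$$
Here $R\subset F_n$ is a normal subgroup of finite index $g$, and $\G$ preserves $R$ and acts trivially on $K=F_n/R$. The modules $H_R$ are the Prym representations studied by Grunewald and Lubotzky \cite{GL}.

For $R=F_n$ and $\G=\Aut(F_n)$, the stable answer is known. Galatius \cite{Ga} treated $l=q=0$. Djament and Vespa \cite{DV,Dj,Ve} and Randal-Williams \cite{RW} treated $lq=0$. Kawazumi and Vespa \cite{KV} assembled all the stable groups into a wheeled PROP $\mathcal H$. They showed that the class
$$h_1\in H^1(\Aut(F_n);B_{1,2}(F_n))$$
of \cite{Ka} generates the wheeled PROP associated with the suspended commutative operad. Lindell \cite{Li} proved their conjecture that this is all of $\mathcal H$.

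For $SL_n(\mathbb Z)$, Borel \cite{Bo} proved that stable cohomology with algebraic coefficients does not change on passing to a finite index subgroup. The corresponding problem for $\Aut(F_n)$ has two difficulties. Its finite index subgroups are not classified, and they carry the new representations $H_R$. The closest computations we know concern surfaces: Putman \cite{Pu} and Zhong \cite{Zh} treat level subgroups of mapping class groups and abelian covers. We solve the problem for $\Aut(F_n)$, for all finite index subgroups and all finite regular covers.

The construction of \cite{KV} makes the groups $H^*(\G;B_{l,q}(R))$ into a wheeled PROP. It contains the elements of $K$ in degree $0$, and the class $h_1$ pulled back from $\Aut(R)$. For $a\in K$ with lift $\tilde a\in F_n$, it also contains the class $\beta_a\in H^1(\G;H_R)$ of the cocycle $\gamma\mapsto[\gamma(\tilde a)\tilde a^{-1}]$. Our main result is the following.

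\begin{THM}[Section \ref{s:prym}]\label{main}
For all $k,l,q$ there is $N(k,l,q)$ such that the following hold for $n\geq N(k,l,q)$ and all $R$ and $\G$ as above.
\begin{enumerate}
\item If $k\neq q-l$, then $H^k(\G;B_{l,q}(R))=0$.
\item If $k=q-l$, its dimension is the coefficient of $x^q/q!$ in
$$(e^{gx}-1)^l\exp\Big((g-1)x+\frac{e^{gx}-1}{g}\Big).$$
\item This group lies in the wheeled PROP generated by $h_1$, $K$ and the $\beta_a$.
\end{enumerate}
\end{THM}

Restriction to a finite index subgroup is injective, so $g=1$ gives the analogue of Borel's theorem.

\begin{COR}
For $n\geq N(k,l,q)$ and every finite index subgroup $\G\subset\Aut(F_n)$, restriction is an isomorphism
$$H^k(\Aut(F_n);B_{l,q}(F_n))\simeq H^k(\G;B_{l,q}(F_n)).$$
\end{COR}

Since $\mathrm{End}(B_{l,q})=B_{l+q,l+q}$, we also obtain rigidity.

\begin{COR}
For $n\geq N(1,l+q,l+q)$, every direct summand $B$ of $B_{l,q}(R)$ satisfies $H^1(\G;\mathrm{End}(B))=0$.
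\end{COR}

The idea that we take from \cite{KV} is that stable classes arise from the corollas of the commutative operad by closing wheels. We turn it into a recursion on the number of tensor factors. Put $\G_{n,s}=F_n^s\rtimes\Aut(F_n)$. Twisted relative homology of a graph gives a functor $\J$ from $\G_{n,s+1}$-modules to $\G_{n,s}$-modules, and we define a \emph{wheel map}
$$\omega:H^{k-1}(\G_{n,s+1};N)\to H^k(\G_{n,s};\J N).$$

\begin{THM}[Theorem \ref{wheel}]
For $n$ large in terms of $k,s,p$, the wheel map is an isomorphism for $N=\J^pV$, where $V$ is any unitary representation of $\G_{n,s+p+1}$.
\end{THM}

This is proved in Section \ref{s:cor}, by comparing an $\Ext$-description of the target of $\omega$ with a complex of corollas.

The recursion starts from the vanishing of the cohomology of $\G_{n,s}$ with unitary coefficients. This is a higher property (T) in the sense of Bader and Sauer \cite{BS}, who discuss it for $\Aut(F_n)$. For us it is only an input: it does not by itself reach the non-unitary modules $H_R^{\otimes q}$, which carry all the classes of positive degree. We need it for every $s$, and we prove it in Part 3. That part uses ultraproducts, so our bound $N(k,l,q)$ is not effective.

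Several tools come from elsewhere. The functor $\J$ is a form of the Long--Moody construction \cite{Lg}. Deducing exactness from angles between invariant subspaces follows Garland and Dymara--Januszkiewicz \cite{DJ}. Nitsche \cite{Ni} used limits of harmonic $1$-cocycles as $n\to\infty$. The projections of Section \ref{s:lim} are those of Olshanski's theory, developed for free groups by Neretin \cite{Ne}. Hodge decompositions were applied to $\Aut(F_n)$ by Djament \cite{Dj}.

\medskip
\textbf{Notation:} Coefficients are complex, $\N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. The letter $V$ denotes a unitary representation, and $P_L$ is the orthogonal projection onto $V^L$. The words ``$n$ large'' refer to a bound depending only on the other integers involved, never on $V$, $R$ or $\G$.

\part{Recollections and preliminary lemmas}

\section{Recollections on the groups $\G_{n,s}$}

\subsection{Graphs and groupoids}
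For a finite connected graph $X$, let $\pi(X)$ be its fundamental groupoid on the set of vertices. Let $\G(X)$ be the group of automorphisms of $\pi(X)$ which fix the objects.

For $S\subset\N$ finite, let $X_{S,s}$ have a base vertex $o$, loops $x_i$ for $i\in S$, and leaves $z_1,\dots,z_s$ oriented towards $o$. Put $G_S=\Aut(F_S)$ and
$$\G_{S,s}=\G(X_{S,s})=F_S^s\rtimes G_S.$$
We write $n$ for $[n]$ in subscripts, and we take unions when $S$ is infinite. The automorphism $\rho_{e,w}$ sends the edge $e$ to $ew$ and fixes the other edges. We abbreviate $\rho_{x_i,w}$ to $\rho_{i,w}$.

An \emph{embedding} $X'\to X$ is a graph morphism which is injective on edges, though not necessarily on vertices. A reduced path in $X$ has a unique \emph{normal form}, as a product of edges outside $X'$ and of maximal subpaths lifting to $X'$. The group $\G(X')$ acts on normal forms factor by factor, and so embeds in $\G(X)$.

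A \emph{model} of $X_{n,s}$ is a finite connected graph $W$ with a set $Z\ni o$ of $s+1$ marked vertices and an isomorphism $\pi_1(W,Z)\simeq\pi(X_{n,s})$. Models are taken up to isomorphism. They are ordered by collapse of forests which do not join two marked vertices.

We use the following results.
\begin{itemize}
\item[(A)] The group $\G_{n,s}$ is of type $FP_\infty$. For $n\geq2$, the poset of models whose marked vertices are univalent and whose other vertices have valence at least $3$ is contractible \cite{CV,Ha,HV}.
\item[(B)] Consider the simplicial complex whose vertices are the pairs $(y,C)$ with $F_n=\la y\ra*C$ and $y\neq1$, and whose simplices are the $G_n$-translates of $\{(x_i,F_{[n]-i})\}_{i\leq p}$. Its connectivity tends to infinity with $n$ (\cite[\S6]{HV}, \cite[\S5.2]{RWW}). The link of a simplex with $p$ vertices is the same complex in rank $n-p$.
\item[(C)] $H^k(G_n;\C)=0$ for $k>0$ and $n$ large \cite{Ga}.
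\item[(D)] For $n\geq7$, the Kazhdan constant of $\mathrm{SAut}(F_n)$ for the Nielsen transvections is at least $cn^{-1/2}$, where $c>0$ is absolute \cite{KKN}. Hence a vector moved by at most $\delta$ by the transvections and by one inversion is within $O(\sqrt n\,\delta)$ of $V^{G_n}$.
\end{itemize}

\subsection{Angles between invariant subspaces}
The first lemma is a trace argument of the kind used in \cite[\S6]{KNO}.

\begin{lm}\label{rel}
Let $n\geq 2$. If $v\in V^{G_n}$ is moved by at most $\delta$ by each $\rho_{z_t,x_1}$, then $v$ is within $\sqrt{8s}\,\delta$ of $V^{\G_{n,s}}$. In particular $\G_{n,s}$ has property (T) for $n\geq7$.
\end{lm}
\begin{proof}
Fix $z=z_t$. By invariance, $\rho_{z,w}$ moves $v$ by at most $\delta$ when $w$ is primitive. Every $w\in F_{[n]-j}$ is the product of the primitive elements $x_j^{-1}$ and $x_jw$. So the projection $p_j$ onto the invariants of $\{\rho_{z,w}:w\in F_{[n]-j}\}$ satisfies $\|(1-p_j)v\|^2\leq4\delta^2$.

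Since inner automorphisms fix $v$, it defines a trace on the von Neumann algebra generated by the $\rho_{z,w}$. Traces are subadditive on joins of projections, so $\|(1-p_1\wedge p_2)v\|^2\leq8\delta^2$. Now $p_1\wedge p_2$ projects onto the invariants of the $t$-th factor $F_n$. These $s$ projections commute with each other and with $G_n$.
\end{proof}

Call $L\subset\G_{n,s}$ \emph{full away from $j$} if it contains $G_{[n]-j}$ and meets $G_n\rho_{z_t,x_i}$ for all $t$ and all $i\neq j$.

\begin{lm}\label{angle}
If $L$ is full away from $j$ and $L'$ is full away from $i\neq j$, then
$$\|P_{L'}P_L-P_{\G_{n,s}}\|=O_s(n^{-1/4}).$$
\end{lm}
\begin{proof}
Let $u\in V^L$ and $u'\in V^{L'}$ be unit vectors, and put $v=P_{G_n}u$. Let $\bar u$ be the average of the vectors $(j\,r)u$ over $r\neq i$. Then $\la u,u'\ra=\la\bar u,u'\ra$. A transvection or an inversion fixes all but two of the averaged vectors, so $\|\bar u-v\|=O(n^{-1/2})$ by (D).

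The element $\rho=\rho_{z_t,x_i}$ commutes with the $(j\,r)$, and $\rho u\in G_nu$. Hence $\la\rho\bar u,v\ra=\la\rho u,v\ra=\|v\|^2$. It follows that $\|\rho v-v\|=O(n^{-1/4})$. By Lemma \ref{rel}, $\bar u$ is within $O_s(n^{-1/4})$ of $P_{\G_{n,s}}u$.
\end{proof}

\subsection{Two homological lemmas}

\begin{lm}\label{exact}
Let $(\mathsf R^\bullet,d=\sum(-1)^id_i)$ be the complex of a semi-cosimplicial Hilbert space, possibly augmented. Suppose that, on $\mathsf R^p$ and $\mathsf R^{p+1}$,
$$\|d_0v\|\geq\|v\|/6,\qquad\|d_0^*d_i-d_{i-1}d_0^*\|\leq\varepsilon\quad(i\geq1).$$
If $\varepsilon$ is small in terms of $p$, the complex is exact at $\mathsf R^p$.
\end{lm}
\begin{proof}
The chain map $d_0^*d+dd_0^*$ is close to $d_0^*d_0$, hence invertible, in both degrees. A cocycle in $\mathsf R^p$ is therefore the image of a cocycle $w$, and so equals $dd_0^*w$.
\end{proof}

In our applications a group acts transitively on the simplices of each dimension. In the basic case, $\mathsf R$ consists of the equivariant functions $\sigma\mapsto f(\sigma)\in V^{L_\sigma}$, for subgroups $L_\sigma\subset L_{\partial_i\sigma}$. Write $P_\sigma=P_{L_\sigma}$. Then $d_0$ is an isometry and $(d_0^*f)(\partial_0\sigma)=P_{\partial_0\sigma}f(\sigma)$. So the hypotheses follow from
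\begin{equation}\label{star}
\|P_{\partial_0\sigma}P_{\partial_i\sigma}-P_{\partial_0\partial_i\sigma}\|\leq\varepsilon.
\end{equation}
For the ordered simplices of a simplicial complex, the alternating cochains form a direct summand, so they inherit exactness.

\begin{lm}\label{lift}
Let $\sC^{\bullet}$ be a complex of $\Lambda$-modules in degrees $\geq 0$. Suppose that for each $j<k$ the \emph{row} $H^j(\Lambda;\sC^\bullet)$ is exact in degree $k+1-j$. Then every class in the kernel of $H^k(\Lambda;\sC^0)\to H^k(\Lambda;\sC^1)$ lifts to the hypercohomology $\mathbb H^k(\Lambda;\sC^\bullet)$.
\end{lm}
\begin{proof}
In the hypercohomology spectral sequence, the differentials $d_r$ with $r\geq2$ leaving $E_r^{0,k}$ have zero target.
\end{proof}

\part{The wheel map}

\section{Definition of the wheel map}

Let $X$ have vertex set $Z$ and base vertex $o$. Let $X^+$ be $X$ with a new leaf $y$ at $o$. The group $\G(X^+)=F\rtimes\G(X)$, where $F=\pi_1(X,o)$, acts on the set $\Omega$ of morphisms from the new vertex to $Z$. This set is the vertex set of the universal cover $T$ of $X$.

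Let $\widehat D$ be the space of functions on $\Omega$ whose value changes along only finitely many edges of $T$. This condition does not depend on the basis of $\pi(X)$. We obtain an exact sequence of $\G(X^+)$-modules
\begin{equation}\label{ext}
0\to\C\to\widehat D\to D\to0,\qquad D=H^1_c(T,\Omega).
\end{equation}
Over $\C[F]$, the module $D$ is free on the edges of $X$.

\begin{defn}
For a $\G(X^+)$-module $N$, put $\J N=\Hom_F(D,N)=H_1(X,Z;N)$. The \emph{wheel map} is the connecting map of \eqref{ext},
$$\omega:H^{k-1}(\G(X^+);N)\to\Ext^k_{\G(X^+)}(D,N)=H^k(\G(X);\J N).$$
\end{defn}

The functor $\J$ is exact. Let $X^{+q}$ be $X$ with leaves $y_1,\dots,y_q$ at $o$. For a representation $V$ of $\G(X^{+q})$, iteration gives
$$\omega^q:V^{\G(X^{+q})}\to H^q(\G(X);\J_X^qV).$$

\begin{lm}\label{nat}
\begin{enumerate}
\item A based embedding $X'\to X$ induces a $\G(X')$-map $\J_X^qV\to\J_{X'}^qV$ which carries $\omega^q(v)$ to $\omega^q(v)$. It is an isomorphism if the embedding is bijective on edges.
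\item Let $X'$ be obtained from $X=X_{n,s}$ by deleting some loops. Over $\G(X')$,
$$\J_X^qV=\bigoplus_\alpha\J_{X'}^{q-|\alpha|}V.$$
Here $\alpha$ selects $|\alpha|$ of the leaves $y_i$, and assigns to each of them either a deleted loop or an earlier selected leaf. In the summand $\alpha$, the representation $V$ is restricted to the group of $X'$ with the unselected leaves. Deleting more loops refines the decomposition.
\end{enumerate}
\end{lm}
\begin{proof}
The first factor of the normal form gives a $\G(X'^+)$-equivariant retraction $\Omega\to\Omega'$. Pullback along it maps the sequence \eqref{ext} for $X'$ to that for $X$. It is the identity on $\C$ and extension by zero on $D$. This gives (1).

Suppose that $X'$ is obtained by deleting loops or leaves at $o$. For a deleted edge $e$, oriented away from $o$, the set of paths beginning with $ye$ is $\G(X')$-invariant. Hence $\J_XN=\J_{X'}N\oplus\bigoplus_eN$. In the copies of $N$, the leaf $y$ counts as deleted. Iteration gives (2).
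\end{proof}

\begin{thm}\label{wheel}
Let $q,k,s\geq0$ and let $n$ be large. For every unitary representation $V$ of $\G_{n,s+q}$, the group $H^k(\G_{n,s};\J^qV)$ is zero if $k\neq q$. If $k=q$, then $\omega^q$ identifies it with $V^{\G_{n,s+q}}$.
\end{thm}

We argue by lexicographic induction on $(q,k)$, for all $s$ at once. The case $(0,0)$ is trivial, and $(0,1)$ is property (T). \emph{Until the end of Section \ref{s:cor}, we fix $(q,k)$ and assume the theorem for all smaller pairs.}

\section{Stability}

We first show that classes are detected in bounded rank.

\begin{prop}\label{inj}
For $m$ large and every $n\geq m$, the restriction
$$H^k(\G_{n,s};\J^qV)\to H^k(\G_{m,s};\J^qV)$$
is injective. The coefficient module is the same on both sides.
\end{prop}
\begin{proof}
By Lemma \ref{nat}(2), it suffices to treat $m=n-1$ and $N=\J^{q'}V$ for each $q'\leq q$.

For a simplex $\sigma$ of the complex (B), let $C_\sigma$ be the intersection of its complements, with $C_\emptyset=F_n$. Let $\mathsf X_\bullet$ be the augmented oriented chain complex with coefficients $\C[F_n/C_\sigma]^{\otimes s}$, graded by the number of vertices. Let $I_\sigma$ be the kernel of $\C[F_n/C_\sigma]\to\C$. The augmentation ideal of a free group is free on the elements $x-1$, for $x$ in a basis. It follows that $I_\sigma=\bigoplus_{v\in\sigma}I_v$, and that the face maps are the projections.

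So $\mathsf X_\bullet$ is filtered by direct sums of shifted augmented chain complexes of links of simplices with at most $s$ vertices. By (B), it is exact in degrees $\leq k$ for $n$ large. Thus $\sC^\bullet=\Hom(\mathsf X_\bullet,N)$ has $\mathbb H^k(\G_{n,s};\sC^\bullet)=0$. By Shapiro's lemma, $H^j(\G_{n,s};\sC^p)$ is the sign-isotypic part of $H^j(\G_{[n]-[p],s};N)$ for the action of $\mathfrak S_p$.

For $N=V$, the row $j=0$ is exact in degrees $\leq k+1$, by Lemmas \ref{angle} and \ref{exact}. In general, let $j<k$. By induction, only the summands $\alpha$ with $|\alpha|=q'-j$ contribute to row $j$, and each contributes $V^{\G_{[n]-[p],s+j}}$. By Lemma \ref{nat}, the face maps preserve $\alpha$ and are inclusions of invariants.

The row is therefore a direct sum indexed by the $\alpha$, up to renumbering of loops. If $\alpha$ uses $a$ loops, its summand is a row of the kind just treated, in rank $n-a$ and shifted by $a$. Lemma \ref{lift} now gives the result.
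\end{proof}

\section{Thick graphs}

In this section we construct a highly acyclic family of models in general position. Call a model \emph{thick} if every vertex other than $o$ carries no loop and is joined to $o$ by at least $k+3$ edges.

\begin{prop}\label{thick}
Let $m\geq2$, and let $n$ be large in terms of $m,s,k$. There is a $\G_{m,s}$-poset $Y$ with $\widetilde H_j(Y)=0$ for $j\leq k$, and an equivariant order-preserving map $\eta\mapsto W(\eta)$ from $Y$ to the thick models of $X_{n,s}$.
\end{prop}
\begin{proof}
Take a model in the poset (A) of rank $m$, with based universal cover $T$. Call the vertices and edge midpoints of $T$ \emph{special}. They form at most $\nu=\nu(m,s)$ orbits under $F_m$. Put $r=\nu+k+1$, and let $Z(T)\subset T^r$ be the set of tuples meeting every special orbit.

For a non-empty union $O$ of special orbits, let $Z_O$ be the set of tuples meeting $O$. The pair $(T^r,Z_O)$ is the $r$-th power of $(T,O)$, so its homology lies in degree $r$. Moreover $Z_O\cup Z_{O'}=Z_{O\cup O'}$. Mayer--Vietoris then gives $\widetilde H_j(Z(T))=0$ for $j<r-\nu$.

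Put two tuples in the same open cell if they differ by an equivariant homeomorphism of $T$ fixing the special points. This makes $Z(T)$ a regular cell complex whose cells are products of simplices. A collapse $T\to T'$ induces a map of face posets $Z(T)\to Z(T')$. Let $Y$ be the Grothendieck construction of this functor. It is equivalent to the homotopy colimit \cite{Th}, so it is $k$-acyclic by (A).

Given $\eta\in Y$, subdivide $T/F_m$ at the images of the $r$ points, and join each of these points to $o$ by $k+3$ new edges. Number the new edges from $m+1$ on. For a new edge $b$, let $x_b$ be the image of the geodesic from the base point of $T$ to the corresponding point, followed by $b$. Add loops at $o$ for the remaining generators. The resulting model $W(\eta)$ is thick and depends equivariantly on $\eta$. Passing to a smaller element of $Y$ collapses a forest.
\end{proof}

\part{Unitary coefficients}

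In this part $q=0$ and $k\geq2$.

\section{Stable classes and contractions}\label{s:lim}

For a unitary representation $V$ of $\G_{\N,s}$, a \emph{stable class} is a family $c_S\in H^k(\G_{S,s};V)$, indexed by the finite sets $S$ and compatible with restriction.

Fix a free resolution of finite type for each $\G_{S,s}$. Cochains are then finite tuples of vectors. For $|S|$ large, the Laplacian in degree $k-1$ is bounded below uniformly in $V$. Otherwise an ultraproduct would contain a non-zero harmonic cochain, contradicting the induction hypothesis (compare \cite{BS}). So every $k$-coboundary has a primitive of proportional norm.

It follows that each class in degree $k$ has a unique harmonic representative, which defines its norm. Moreover, for a bounded sequence of cocycles, the norm of the ultraproduct class is the limit of the norms of the classes.

\begin{lm}\label{limit}
Suppose that there are non-zero classes $c^n\in H^k(\G_{n,s};V_n)$ for infinitely many $n$. Then there is a non-zero stable class. If $s\geq 1$ and the $c^n$ vanish on $\G_{n,s-1}$, it can be chosen to vanish on every $\G_{S,s-1}$.
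\end{lm}
\begin{proof}
Fix $m_0$ large. By Proposition \ref{inj}, we can normalize $c^n$ to have norm $1$ on $\G_{m_0,s}$. For each $m\geq m_0$, the norms on $\G_{m,s}$ are then bounded. Otherwise, rescaling and taking an ultraproduct would give a non-zero class on $\G_{m,s}$ vanishing on $\G_{m_0,s}$. The ultraproduct of the $c^n$ has the required properties.
\end{proof}

Put $M(S)=V^{G_{\N-S}}$ and let $Q_S$ be the projection onto it. This projection commutes with $\G_{S,s}$. If $c$ is stable, then $c_S$ is invariant under the centralizing group $G_{\N-S}$. Hence the entries of its harmonic representative lie in $M(S)$.

\begin{lm}\label{contr}
We have $Q_SQ_{S'}=Q_{S\cap S'}$.
\end{lm}
\begin{proof}
Let $v\in M(S')$. Choose permutations $\sigma_i$ which fix $S$ pointwise and move $S'-S$ to pairwise disjoint sets. Each element of $G_{\N-(S\cap S')}$ fixes almost all the $\sigma_iv$. So a weak limit point $v'$ of this sequence lies in $M(S\cap S')$. Since $Q_S\sigma_iv=Q_Sv$, we get $Q_Sv=v'$.
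\end{proof}

We can therefore define commuting projections $E_j$ on $\bigcup_SM(S)$, by setting $E_j=Q_{S-j}$ on $M(S)$. The operator $E_j$ commutes with $\G_{\N-j,s}$. It removes the index $j$, and plays the part of a contraction.

\begin{lm}\label{hardy}
Let $A\subset S$, and let $B$ consist of three indices outside $S$. Put $\nabla v=(\rho_{b,x_a}v-v)_{a\in A,b\in B}$, and let $P$ be the projection onto $\ker\nabla$. Then
$$\|Q_S(1-P)v\|\leq7\|\nabla v\|\qquad\text{for all }v\in V.$$
\end{lm}
\begin{proof}
For $w\in F_A$, the operator $t_w=Q_S\rho_{b,w}$ on $M(S)$ is independent of $b\notin S$. For distinct $b_i$, contracting one index at a time gives $Q_S\prod\rho_{b_i,w_i}=\prod t_{w_i}$ on $M(S)$. So the $t_w$ commute.

The element $\rho_{b,w}\rho_{b',w}$ is conjugate to $\rho_{b,w}$ by $\rho_{b',x_b}$. Hence $t_w^2=t_w$, and $t_w$ is the projection onto the vectors of $M(S)$ fixed by $\rho_{b,w}$. For a character $\chi$ of the $C^*$-algebra generated by the $t_w$, the set $\{w:\chi(t_w)=1\}$ is thus a subgroup of $F_A$. Let $\Xi$ be its Schreier graph, and let $\delta\in\ell^2(\Xi^3)$ be the Dirac mass at the base point. With $\Delta=\nabla^*\nabla$, we have
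\begin{equation}\label{char}
\chi\big(Q_Sf(\Delta)|_{M(S)}\big)=\la f(\Delta)\delta,\delta\ra
\end{equation}
for polynomial $f$, and hence for continuous $f$.

Choose nested connected sets $\Xi_i\subset\Xi$ of size $\min(2^i,|\Xi|)$ containing the base point. Let $\mu_i$ be the uniform probability on $\Xi_i^3$. A connected graph with $j$ vertices has spectral gap at least $j^{-2}$, and so does its Cartesian cube. As $\|\mu_i-\mu_{i+1}\|\leq2^{-3i/2}$, we can write $\mu_i-\mu_{i+1}=\nabla^*\varphi_i$ with $\|\varphi_i\|\leq2^{1-i/2}$. Summing gives $(1-P)\delta=\nabla^*\varphi$ with $\|\varphi\|\leq7$.

For $f(t)=t/(t+\varepsilon)^2$, the right side of \eqref{char} is therefore at most $49$. Thus $\|Q_Sf(\Delta)^{1/2}\|\leq7$. Apply this operator to $\Delta^{1/2}v$ and let $\varepsilon\to0$.
\end{proof}

Let $\Theta_S$ be the group generated by $G_{\N-S}$ and the $\rho_{b,w}$ with $b\notin S$ and $w\in F_S$. Call $V$ \emph{smooth} if $\Theta_S$ fixes $M(S)$ pointwise for all $S$.

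\begin{prop}\label{smooth}
Every stable class comes from a smooth subrepresentation.
\end{prop}
\begin{proof}
Let $|A|$ be large, and let $B_1,\dots,B_{k+1}$ be disjoint triples outside $A$. Put $S_i=A\cup B_1\cup\dots\cup B_i$. Let $\Pi_i\simeq F_A^{3i}$ be generated by the $\rho_{b,w}$ with $b\in S_i-A$ and $w\in F_A$. Define $\nabla_i$ and $P_i$ from $A$ and $B_i$ as in Lemma \ref{hardy}.

The operator $\phi_i=Q_{S_{i-1}}(1-P_i)$ commutes with $\Pi_{i-1}\rtimes\G_{A,s}$. Together with restriction, it gives
$$H^k(\Pi_i\rtimes\G_{A,s};V)\to H^k(\Pi_{i-1}\rtimes\G_{A,s};V).$$
By Lemma \ref{hardy}, $\phi_i$ factors $\Pi_{i-1}$-equivariantly through $\nabla_i$. But $\nabla_i$ kills the classes of $\Pi_{i-1}$ restricted from $\Pi_i$, since these are invariant under the centralizer. The displayed map is thus zero on the $E_2$-pages of the Hochschild--Serre spectral sequences, so it raises filtration. The composite of all $k+1$ maps is therefore zero.

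On $M(A)$, every $\phi_i$ restricts to the same positive operator $\phi=Q_A(1-P_1)$. The harmonic representative $h$ of $c_A$ thus satisfies $\phi^{k+1}h=0$. Hence $\phi h=0$, and so $P_1h=h$. This shows that the entries of $h$ are fixed by $\Theta_A$.

So $c$ comes from the closure $V_0$ of $\bigcup_SV^{\Theta_S}$, which is a subrepresentation. For $v\in V^{\Theta_{S'}}$ and $S\subset S'$, the proof of Lemma \ref{contr} shows that $Q_Sv\in V^{\Theta_S}$. Hence $V_0$ is smooth.
\end{proof}

\section{The case $q=0$}

\subsection{Removing a leaf}

\begin{prop}\label{leaf}
For $s\geq1$ and $n$ large, the restriction $H^k(\G_{n,s};V)\to H^k(\G_{n,s-1};V)$ is injective.
\end{prop}
\begin{proof}
By Lemma \ref{limit} and Proposition \ref{smooth}, it suffices to consider a stable class $c$ with smooth coefficients which vanishes on every $\G_{S,s-1}$, and to prove that $c_A=0$.

Let $B$ consist of $k+1$ indices outside $A$. Let $\Lambda=F_A^B\rtimes\G_{A,s}$, where the factor $b$ consists of the $\rho_{b,w}$. For $I\subset B$, define a section $\iota_I:\G_{A,s}\to\Lambda$ as follows: if $\gamma(z_s)=z_sw$, then $\iota_I(\gamma)$ also sends $x_b$ to $x_bw$ for $b\in I$. If $b\in I$, the image of $\iota_I$ fixes $z_sx_b^{-1}$. It is then conjugate into $\G_{A\cup B,s-1}$, so $\iota_I^*c=0$.

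Let $c'$ be the projection of $c|_\Lambda$ to the coefficients $V^{F_A^B}$. Let $r_b$ be the retraction of $\Lambda$ which kills the factor $b$. The idempotent $\prod_b(1-r_b^*)$ vanishes on $H^j(F_A^B;\C)$ for $j\leq k$. By Hochschild--Serre it is nilpotent, hence zero, on $H^k(\Lambda;V^{F_A^B})$.

Applying $\iota_B^*$ gives $\sum_I(-1)^{|I|}\iota_I^*c'=0$, so $\iota_\emptyset^*c'=0$. By smoothness, this class is $c_A$.
\end{proof}

\subsection{The complex of contractions}
Let $s=0$, let $V$ be smooth with $M(\emptyset)=0$, and put $M=M([n])$. Call a tuple $(C_1,\dots,C_p)$ of subgroups of $F_n$ \emph{standard} if it lies in the orbit of $(F_{[n]-1},\dots,F_{[n]-p})$.

For $I\subset[n]$, let $L_I$ be the common stabilizer of the $F_{[n]-i}$, $i\in I$. Its elements preserve $F_{[n]-I}$, and send each $x_i$ with $i\in I$ to $ux_i^{\pm1}u'$, where $u,u'\in F_{[n]-I}$. Thus
$$L_I\simeq\G_{n-|I|,2|I|}\rtimes(\mathbb Z/2)^I.$$
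By smoothness, $L_{\{j\}}$ preserves $M([n]-j)$. So for $C=\gamma F_{[n]-j}$, the projection $E_C=\gamma E_j\gamma^{-1}$ of $M$ is well defined. The projections attached to a standard tuple commute.

\begin{lm}\label{lower}
If $v\in M^{L_I}$ and $j\in[n]-I$, then $\|v\|\leq6\|(1-E_j)v\|$.
\end{lm}
\begin{proof}
Put $\delta=\|(1-E_j)v\|$, $S=[n]-j$ and $b=n+1$. For $B\subset S$, put $\theta_B=\prod_{i\in B}\rho_{i,x_b}$. The transposition $(j\,b)$ moves $v$ by at most $2\delta$, and it conjugates $\theta_B$ into $L_I$. Hence $\|\theta_Bv-v\|\leq4\delta$.

Write $v=\sum_{A\subset S}v_A$, where $v_A=\prod_{i\in A}(1-E_i)\prod_{i\in S-A}E_i\,v$. By smoothness, the $\theta_B$ commute with the $E_i$ for $i\in S$.

Let $i\in A$. The automorphism $\rho_{i,x_b}$ equals $\gamma\,(i\,b)\,\gamma'$, where $\gamma(x_b)=x_ix_b$ and $\gamma'(x_b)=x_b^{-1}x_i$ define elements of $\Theta_{[n]}$. Since $(i\,b)v_A$ is fixed by $E_i$, we get $\la\rho_{i,x_b}v_A,v_A\ra=0$. Pairing each $B\not\ni i$ with $B\cup\{i\}$, we see that the average over $B$ of $\|\theta_Bv_A-v_A\|^2$ is at least $\|v_A\|^2/2$.

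It follows that $\sum_{A\neq\emptyset}\|v_A\|^2\leq32\delta^2$. Finally $E_jv_\emptyset\in M(\emptyset)=0$, so $\|v_\emptyset\|\leq\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wheel} for $q=0$]
By Proposition \ref{leaf}, we may assume $s=0$. We must show that a stable class $c$ with smooth coefficients is zero. By (C), we may assume $M(\emptyset)=0$. Fix $m$, take $n$ large, and regard $c_{[n]}$ as an element of $H^k(G_n;M)$.

Let $\sC^p$ be the module of alternating functions $f$ on standard $p$-tuples such that $f(C_1,\dots,C_p)\in\prod_i(1-E_{C_i})M$. Then $\sC^0=M$. Define
$$(df)(C_0,\dots,C_p)=\sum_i(-1)^i(1-E_{C_i})f(C_0,\dots,\widehat{C_i},\dots,C_p).$$

We check the hypotheses of Lemma \ref{lift}. The rows $0<j<k$ vanish in degrees $\leq k+1$, by Shapiro's lemma and induction.

For row $0$, consider all equivariant functions on ordered tuples. Again $(d_0^*f)(\partial_0\sigma)=P_{\partial_0\sigma}f(\sigma)$, and $P_{\partial_0\sigma}$ commutes with $E_{C_i}$ for $i\geq1$. So the hypotheses of Lemma \ref{exact} follow from Lemma \ref{lower} and \eqref{star}. The estimate \eqref{star} is Lemma \ref{angle} inside $\G_{n-|I|,2|I|}$. The factor $(\mathbb Z/2)^I$ plays no role, since it fixes the vectors concerned.

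Finally, $(1-E_n)c_{[n]}$ vanishes on $G_{n-1}$, because $c_{[n-1]}$ has values in $M([n-1])$. By Proposition \ref{leaf} it vanishes on $\G_{n-1,2}$, and hence on $L_{\{n\}}$. Therefore $c_{[n]}$ lifts to $\mathbb H^k(G_n;\sC^\bullet)$.

Now take $Y$ from Proposition \ref{thick}. To each edge $e$ of $W(\eta)$, attach the subgroup $C_e=\pi_1(W(\eta)-e,o)$. Edges whose removal leaves the graph connected give a standard tuple. By thickness, this applies to any $k+2$ edges, so the $E_{C_e}$ commute. It also applies to the $n$ edges outside a maximal tree, so $\prod_eE_{C_e}=0$.

Let $\sC(\eta)$ be the quotient of $\sC$ obtained by restricting to tuples of the $C_e$. Decompose $M$ into joint eigenspaces of the $E_{C_e}$. In degrees $\leq k+1$, this writes $\sC(\eta)$ as a sum of augmented cochain complexes of non-empty simplices. So $\sC(\eta)$ is exact in degrees $\leq k$.

The $G_m$-map $\sC\to M\to C^*(Y;M)$ factors through $\mathrm{holim}_\eta\,\sC(\eta)$, whose hypercohomology vanishes in degree $k$. Since $Y$ is $k$-acyclic, the map $H^k(G_m;M)\to H^k_{G_m}(Y;M)$ is injective. Hence $c_{[m]}=0$.
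\end{proof}

\part{The wheeled PROP of a finite cover}

\section{The complex of corollas}\label{s:cor}

In this section we carry out the induction step for $q\geq1$. Put $X=X_{n,s}$, $\G^+=\G(X^+)$ and $N=\J^{q-1}V$. We have to show that
$$\omega:H^{k-1}(\G^+;N)\to\Ext^k_{\G^+}(D,N)$$
is an isomorphism.

\subsection{Corollas}

\begin{defn}
Let $I$ be a non-empty finite set. A \emph{corolla} on $I$ consists of a connected finitely generated free groupoid $\pi'$ with objects $Z\sqcup I$, and an isomorphism $\pi'/I\simeq\pi(X^+)$ fixing $Z$. Here $\pi'/I$ is obtained by gluing $I$ to a single object. Corollas are taken up to isomorphisms fixing the objects.
\end{defn}

The group $\G^+$ acts transitively on the corollas on $I$, with stabilizer $\G_{n-|I|+1,s+|I|}$. There is a single corolla on a singleton. A surjection $I\to I'$ acts on corollas by partial gluing, and this is how the commutative operad enters. A corolla $\kappa$ also defines a surjection $f_\kappa:\Omega\to I$, which records the origin of the first factor of the normal form.

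Let $\mathcal B(S)$ be the set of corollas on non-empty subsets of $S$. This is a functor of the finite set $S$. Evaluate it on the simplicial circle, whose set of $p$-simplices is $\{0,\dots,p\}$. Let $\widetilde C_*(\mathcal B)$ be the reduced normalized chain complex of the resulting simplicial set.

\begin{prop}\label{acyc}
For $n$ large, $\Ext^j_{\G^+}(\widetilde C_*(\mathcal B),N)=0$ for $j\leq k+1$.
\end{prop}
\begin{proof}
The non-degenerate $p$-simplices are the corollas on $\{0,\dots,p\}$ and those on $\{1,\dots,p\}$. The former span a subcomplex, whose faces glue cyclically consecutive pairs. In the quotient, the faces glue consecutive pairs. We treat these two complexes separately.

For a corolla $\kappa$, let $L_\kappa\subset\G_{n,s+q}$ be the automorphism group of $\pi'$ with the leaves $y_2,\dots,y_q$ attached at $o$. Gluing is an embedding which is bijective on edges. By Lemma \ref{nat}(1) and induction, the cohomology of the stabilizer of $\kappa$ with coefficients in $N$ is therefore $V^{L_\kappa}$, concentrated in degree $q-1$, in the range needed. The restriction maps are the inclusions.

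Each of the two spectral sequences thus has a single row, of the basic form described after Lemma \ref{exact}. In the cyclic row, the differential leaving degree $0$ is zero, and we need exactness only in positive degrees. So it remains to prove \eqref{star} when the two faces glue distinct pairs $\{a,a'\}$ and $\{b,b'\}$. If the pairs overlap, we name their common element $a=b$.

Choose a basis of $\pi'$ consisting of loops and leaves at $o$. After both gluings, write $z_{a'}=z_ax_j$ and $z_{b'}=z_bx_i$, with two new loops $x_j$ and $x_i$. This identifies the group of the doubly glued corolla with some $\G_{n',s'}$, where $n-n'$ and $s'$ are bounded.

Consider the subgroup for which $a$ and $a'$ remain unglued. It contains $G_{[n']-j}$, and the $\rho_{z,x_r}$ for $z\neq z_a$ and $r\neq j$. It also contains the automorphisms
$$z_a\mapsto z_ax_r,\qquad x_j\mapsto x_r^{-1}x_j\qquad(r\neq j).$$
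So it is full away from $j$. In the same way, the other subgroup is full away from $i$. Lemma \ref{angle} gives \eqref{star}.
\end{proof}

\subsection{Comparison with $D$}
We use the Hodge decomposition \cite[\S4.5, \S6.4]{Lo}. For a functor from pointed finite sets to $\C$-vector spaces, the Eulerian idempotents split its normalized complex on the circle, naturally, into summands indexed by weight. For the functor $S\mapsto\C[S^I]$, this complex computes the homology of the torus $(S^1)^I$. Its homology in degree $i$ is spanned by antisymmetrized simplices, so it has weight $i$.

Let $\widehat\cP$ be the weight one summand of $\widetilde C_*(\mathcal B)$, shifted down by one. Send a corolla $\kappa$ on a subset of $\{0,1\}$ to the indicator function of $f_\kappa^{-1}(1)$. By additivity of indicator functions, this defines a chain map $\widehat\cP\to\widehat D$. The corolla on $\{1\}$ spans a subcomplex $\C$ and maps to the constant function $1$. Putting $\cP=\widehat\cP/\C$, we obtain
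$$\epsilon:\cP\to D.$$

A corolla $\kappa$ on $I$ gives natural injections $S^I\to\mathcal B(S)$. Hence it gives a subcomplex $\cP_\kappa\subset\cP$, which is a resolution of $\C^I/\C\subset D$. If $\kappa'$ is a gluing of $\kappa$, then $\cP_{\kappa'}\subset\cP_\kappa$.

Call a model $W$ \emph{generic} if its unmarked vertices have valence at least $3$, and if it stays connected when it is cut open at any one unmarked vertex or edge midpoint. Thick models are generic. A lift of such a point to the based universal cover $\widetilde W$ determines a path from that point to $o$. Identifying this path with $y$ and cutting, we get a corolla. Its function $f_\kappa$ partitions $\Omega\subset\widetilde W$ into the branches at the lifted point. Let $\cP(W)$ be the sum of all the corresponding complexes $\cP_\kappa$.

\begin{lm}\label{carrier}
If $W_0\to\dots\to W_p$ is a chain of collapses of generic models, then $\epsilon$ makes $\sum_i\cP(W_i)$ a resolution of $D$.
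\end{lm}
\begin{proof}
First let $p=0$. Let $u$ range over the unmarked vertices of $\widetilde W$, and $e$ over its edges. Every branch meets $\Omega$. So a non-constant function on $\Omega$ can be constant on the branches at two different points only if both lie in one closed edge $e$, and it then factors through the corolla of $e$. This gives an exact sequence
$$0\to\bigoplus_{u\in e}\cP_e\to\bigoplus_u\cP_u\oplus\bigoplus_e\cP_e\to\cP(W)\to0.$$
The homology of $\cP_u$ is $H^1_c$ of the open star of $u$, and that of $\cP_e$ is $H^1_c$ of the open edge. These open sets cover $\widetilde W-\Omega$, which has $H^0_c=0$ and $H^1_c=D$. The claim follows from Mayer--Vietoris.

In general, consider the subtrees of $W_0$ which are preimages of unmarked vertices of the $W_i$. Any two are nested or disjoint. Let $W'$ be obtained from $W_0$ by collapsing the maximal ones. Each corolla of $W'$ is a corolla of some $W_i$, so $W'$ is generic. Each corolla of each $W_i$ is a gluing of a corolla of $W'$. Hence $\sum_i\cP(W_i)=\cP(W')$.
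\end{proof}

\begin{proof}[Proof of Theorem \ref{wheel} for $q\geq1$]
The composite
$$H^{k-1}(\G^+;N)\xrightarrow{\ \omega\ }\Ext^k_{\G^+}(D,N)\xrightarrow{\ \epsilon^*\ }\Ext^k_{\G^+}(\cP,N)$$
is the connecting map of $0\to\C\to\widehat\cP\to\cP\to0$. It is an isomorphism by Proposition \ref{acyc}. So it suffices to show that $\epsilon^*$ is injective.

Choose $m$ as in Proposition \ref{inj}, and then $Y$ as in Proposition \ref{thick}. Let $\Lambda\subset\G^+$ be the preimage of $\G_{m,s}$, and let $\mathsf F$ be a free $\Lambda$-resolution of $D$. For a simplex $\sigma$ of $Y$, put $\cP(\sigma)=\sum_{\eta\in\sigma}\cP(W(\eta))$. These complexes increase with $\sigma$ and depend equivariantly on it. By Lemma \ref{carrier}, each of them resolves $D$.

By induction on the degree, we can therefore construct a $\Lambda$-chain map $C_*(Y)\otimes\mathsf F\to\cP$ over $D$ which sends $\sigma\otimes\mathsf F$ into $\cP(\sigma)$. Since $Y$ is $k$-acyclic, the map
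$$\Ext^k_\Lambda(D,N)\to\Ext^k_\Lambda(C_*(Y)\otimes\mathsf F,N)$$
is injective. A class killed by $\epsilon^*$ thus vanishes in $\Ext^k_\Lambda(D,N)=H^k(\G_{m,s};\J^qV)$. By Proposition \ref{inj}, it is zero.
\end{proof}

\section{Cohomological classes of a finite cover}\label{s:prym}

We now deduce Theorem \ref{main}. Put $\Lambda_s=R^s\rtimes\G$, a finite index subgroup of $\G_{n,s}$. Let $\widetilde X$ be the $K$-cover of $X_{n,s}$. The group $\Lambda_s$ acts on $\pi(\widetilde X)$ and fixes its $g(s+1)$ objects. We get an exact sequence of $\Lambda_s$-modules
\begin{equation}\label{cover}
0\to H_R\to C_1(\widetilde X)\to\C^{g(s+1)-1}\to0.
\end{equation}

Its extension classes $u_\zeta\in H^1(\Lambda_s;H_R)$ are indexed by the vertices $\zeta$ other than the base point. Let $u_t$ be the class of the cocycle which abelianizes the $t$-th factor $R$. Up to signs, the $u_\zeta$ are the classes $\beta_a$ for $a\neq1$, and the classes $a\cdot u_t\pm\beta_a$ for $a\in K$ and $t\leq s$.

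The sequence \eqref{ext} for the free group $R$, with no leaves, pulls back along the map $\Lambda_{s+1}\to R\rtimes\Aut(R)$ given by the last factor. For a $\G$-module $N$, it gives
$$\omega_R:H^{j-1}(\Lambda_{s+1};N)\to H^j(\Lambda_s;H_R\otimes N).$$

\begin{prop}\label{rec}
For $n$ large in terms of $j,s,p$, the products with the $u_\zeta$ and the map $\omega_R$ give an isomorphism
$$\bigoplus_\zeta H^{j-1}(\Lambda_s;H_R^{\otimes p})\ \oplus\ H^{j-1}(\Lambda_{s+1};H_R^{\otimes p})\ \xrightarrow{\ \simeq\ }\ H^j(\Lambda_s;H_R^{\otimes p+1}).$$
\end{prop}
\begin{proof}
For a $\Lambda_{s+1}$-module $N$, put $\J_RN=\Hom_R(D,N)$. Coinduction to the groups $\G_{n,\bullet}$ carries $\J_R$ to $\J$. It carries the trivial module to a finite permutation representation, which is unitary. So Theorem \ref{wheel}, the sequence \eqref{ext} and Shapiro's lemma give
$$\Ext^i_{\Lambda_{s+1}}(\widehat D,\J_R^p\C)=0\qquad(i\leq j).$$

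If the last factor $R$ acts trivially on $N$, then $\J_RN=C_1(\widetilde X)\otimes N$. By \eqref{cover} and the exactness of $\J_R$, the module $\J_R^p\C$ contains $H_R^{\otimes p}$, and the quotient is an iterated extension of lower tensor powers. Induction on $p$ gives the same vanishing with coefficients $N=H_R^{\otimes p}$. Hence
$$\omega:H^{i-1}(\Lambda_{s+1};N)\to H^i(\Lambda_s;C_1(\widetilde X)\otimes N)$$
is an isomorphism for $i\leq j$.

Restricting functions from $\Omega$ to the $R$-orbit of the base point maps \eqref{ext} to the corresponding sequence for $R$. So $\omega$ is $\omega_R$ followed by the map induced by $H_R\subset C_1(\widetilde X)$. The long exact sequence of \eqref{cover} tensored with $N$ therefore splits as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only finitely many values of $j,s,p$ occur below, so a single bound on $n$ suffices.

By Theorem \ref{wheel} for $q=0$ and Shapiro's lemma, $H^*(\Lambda_s;\C)$ is concentrated in degree $0$ in the range considered. By Proposition \ref{rec}, $H^*(\Lambda_s;H_R^{\otimes p})$ is then concentrated in degree $p$. Its dimension $a(p,s)$ satisfies
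$$a(0,s)=1,\qquad a(p+1,s)=(g(s+1)-1)\,a(p,s)+a(p,s+1).$$
Differentiation shows that the solution of this recursion is given by
$$\sum_pa(p,s)\frac{x^p}{p!}=e^{gsx}\exp\Big((g-1)x+\frac{e^{gx}-1}{g}\Big).$$

The class $u_t$ restricts to the identity in $H^1(R;H_R)=\mathrm{End}(H_R)$. By the Leray--Hirsch argument, contraction with the products $\prod_{t\in I}u_t$ therefore gives
\begin{equation}\label{LH}
\bigoplus_{I\subset[s]}H^{j-|I|}(\G;B_{|I|,q}(R))\simeq H^j(\Lambda_s;H_R^{\otimes q}).
\end{equation}
Taking $s=l$ gives (1). Binomial inversion replaces $e^{gsx}$ by $(e^{gx}-1)^l$, which gives (2).

For (3), let $\mathcal K$ be the wheeled PROP generated by $h_1$, $K$ and the $\beta_a$. By \cite{KV} and \cite[Theorem A]{Li}, it contains every class pulled back from the stable cohomology of $\Aut(R)$. Note that $R$ has rank at least $n$. Call a class of $\Lambda_s$ \emph{tautological} if its components in \eqref{LH} lie in $\mathcal K$.

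The square $u_t\cup u_t$ is pulled back from $R\rtimes\Aut(R)$, so it is tautological. Hence multiplication by $u_t$ preserves tautological classes, and so does multiplication by each $u_\zeta$.

A tautological class of $\Lambda_{s+1}$ has the form $c_0+\la c_1,u_{s+1}\ra$, where $c_0$ and $c_1$ come from $\Lambda_s$ and have components in $\mathcal K$. Being a connecting map, $\omega_R$ is natural in the coefficients and linear over the cohomology of $\Lambda_s$. So it sends this class to
$$\pm\, c_0\cup\omega_R(1)\pm\la c_1,\omega_R(u_{s+1})\ra.$$
Both $\omega_R(1)$ and $\omega_R(u_{s+1})$ are pulled back from $\Aut(R)$, so the result is tautological. By Proposition \ref{rec} and induction on $q$, every class is tautological.
\end{proof}

For $R=F_n$ and $\G=\Aut(F_n)$, the stable range is $n\geq2k+l+q+3$ by \cite{Li}. We expect a similar range in general, although our argument does not give one.

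\begin{conj}
The bound $N(k,l,q)$ in Theorem \ref{main} can be chosen linear in $k+l+q$.
\end{conj}

\end{document}
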